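\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Quasiconformal maps of Carnot groups of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ii}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem*{rankcr}{Rank one criterion}
\newtheorem*{kmxthm}{Kleiner--M\"uller--Xie theorem}
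\newtheorem*{appthm}{Approximation theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{abstract}
We describe all global quasiconformal homeomorphisms of Carnot groups with
infinite-dimensional Tanaka prolongation, other than Euclidean spaces and
Heisenberg groups. This answers the global form of a question of Kleiner,
M\"uller and Xie. If the group has no Euclidean factor and no Heisenberg
central factor, every such map is an affine map composed with a shear along a
canonical commutative ideal, and the shears are the solutions of an explicit
linear system. Heisenberg central factors add one quadratic term to this
system. The examples include jet spaces and a group whose shears are given by
CR functions.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the group of quasiconformal homeomorphisms of a
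Carnot group that has infinitely many independent contact vector fields. The
best known Carnot groups of this kind are $\R^n$ and the Heisenberg groups,
where quasiconformal maps are very flexible. The next examples are the jet
spaces $J^k(\R,\R)$, $k\ge2$. Xie~\cite{xie1} proved that on these spaces every
global quasiconformal map is, up to an affine map, the addition of the jet of a
fixed function. We extend this description to all cases.

Let $\m=V_1\oplus\dots\oplus V_s$ be a real graded nilpotent Lie algebra
generated by $V_1$. The \emph{Carnot group} $G$ is the corresponding simply
connected group with a Carnot--Carath\'eodory metric $d$. We write $H$ for the
group of graded automorphisms. It contains the dilations $\delta_t$, $t\ne0$.
An \emph{affine map} is a composition of an element of $H$ and a left
translation $L_g$. The group $G$ is of \emph{finite} or \emph{infinite type}
(rigid or non-rigid) according to the dimension of the Tanaka prolongation $\g$
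of $\m$~\cite{tanaka}.

Doubrov and Radko~\cite{dr} showed that infinite type is caused by elements
$y\in V_1\otimes\C$ with $\rank\ad y\le1$, and that each such element generates
a commutative ideal. Kleiner, M\"uller and Xie~\cite{kmx1,kmx2},
continuing~\cite{xie2,lx}, used this criterion to prove that, with the
classical exceptions, quasiconformal maps of groups of infinite type are
bi-Lipschitz and virtually preserve a foliation. After Theorem~1.12
of~\cite{kmx1}, and again in the introduction of~\cite{kmx2}, they raise the
question of describing these maps in the manner of~\cite{xie1}. They note that
no description is known, locally or globally, even for smooth maps.

Our main result, Theorem~\ref{thm:1}, gives the global description for every
such group. As in~\cite{dr}, the flexibility is carried by a commutative ideal
and by elements of rank one. The ideal is defined in terms of $\m$ alone, but
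it can be larger than the one generated by the real elements of rank one. As an
application we obtain a Mostow type theorem for nilmanifolds.

A group of infinite type may contain any group of finite type as a factor. So
the proof requires the following fact, which we have not found in the
literature: global bi-Lipschitz maps of groups of finite type are affine
(Theorem~\ref{thm:2}). For smooth maps it is due to Cowling and
Ottazzi~\cite{co}, and smoothness of $C^2$ and $C^1$ contact maps is proved
in~\cite{ow,lelmi}. We prove it in Sections~\ref{sec:fin} and~\ref{sec:irr}.

Several techniques are borrowed. Invariant coset foliations come
from~\cite{xie2,lx}, conjugation of translations from~\cite{ow}, and estimates
by blow-up from~\cite{simon}. Shrinking supports by commutators is classical,
see~\cite{epstein}. We also use weak continuity of minors as in~\cite{tartar},
invariant cones as in~\cite{vinberg}, and the extreme cycles of
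Kostant~\cite{kostant}. The last section contains examples.

\section{Rank one criterion and contact equations}
\begin{rankcr}[\cite{dr,ow}]
$G$ is of infinite type if and only if $\rank\ad y\le1$ for some non-zero
$y\in V_1\otimes\C$. If $y\in V_1$ has rank one and $[y,X]=\xi(X)z$ for
$X\in V_1$, then $X\mapsto\xi(X)y$, extended by zero to $[\m,\m]$, is a
derivation.
\end{rankcr}

\begin{kmxthm}[\cite{kmx1,kmx2}]
Let $G$ be of infinite type, and neither commutative nor a real Heisenberg
group. Then all quasiconformal homeomorphisms $f\colon G\to G$ are
bi-Lipschitz. If $G$ is a complex Heisenberg group, they are affine. Otherwise
there is a subspace $0\ne W\subsetneq V_1$ such that, for each $f$, the subspace
$Df(x)W$ is almost everywhere independent of $x$.
\end{kmxthm}

Here $Df(x)\in H$ is the Pansu differential, which exists almost
everywhere~\cite{pansu}. From now on a \emph{map} is a bi-Lipschitz
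homeomorphism between open subsets of $G$. It is \emph{global} if both subsets
are $G$. We identify $\m$ with the left-invariant vector fields, write $x_j$ for
the components of $\log x$, and denote by $B_r$ the ball of radius $r$ about $e$.

On a connected set, $f$ is determined up to a left translation by the
derivatives $Xf_1=Df\,X$, $X\in V_1$. If $f$ is global and $Df$ preserves a
subspace $U\subset V_1$, then $f$ permutes the left cosets of the subgroup
generated by $U$ (see~\cite{lx}).

The \emph{displacement} $w$ of $f$ is defined by $f(x)=x\exp w(x)$. It satisfies
\begin{equation}\label{eq:mc}
Df\,X=e^{-\ad w}X+\frac{1-e^{-\ad w}}{\ad w}\,Xw,\qquad X\in V_1.
\end{equation}
Let $\cL w$ be the collection of all $Xw_{j+1}+[X,w_j]$, $j\ge1$. Then
$\nabla w_1=Df-1$ on $V_1$, and
\begin{equation}\label{eq:lin}
\cL w=P(w)\nabla w_1+Q(w).
\end{equation}
Here $P$ and $Q$ are polynomials vanishing at $0$ to first and second order, and
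the equation for $w_{j+1}$ has only $w_1,\dots,w_j$ on the right.

The solutions of $\cL w=0$ are the contact vector fields. If $G$ is of finite
type, then on any connected open set they form the algebra
$\g=\m\oplus\g_0\oplus\g_1\oplus\cdots$ of polynomial fields~\cite{tanaka}. By
convolution the same holds for distributional solutions. In this case smooth
maps are analytic~\cite{ow,kmx1}, and smooth global maps are affine~\cite{co}.

Let $\nu=\sum j\dim V_j$, and let $f_r$ be the center of mass mollification of
$f$ at scale $r$. It is smooth in $(x,r)$, and the construction commutes with
left translations and dilations.

\begin{appthm}[{\cite[Theorem 1.20]{kmx1}}]
Let $\alpha,\beta$ be left-invariant forms of complementary degrees and of
weights $a$ and $\nu-a$. Then $f_r^*\alpha\wedge\beta\to(Df)^*\alpha\wedge\beta$
in $L^1_{\mathrm{loc}}$ as $r\to0$.
\end{appthm}

We also use the Piola identity, a special case of~\cite[Theorem 1.16]{kmx1}:
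for $X\in V_1$ the field $(\det Df)\,Df^{-1}X$ has zero divergence.
Determinants of elements of $H$ are taken on $\m$.

\section{Quasiconformal maps of groups of infinite type}
Let $E$ be the space of central elements in $V_1$. Then $G=G'\times E$, and
global maps permute the cosets of $E$. Hence they are exactly the maps
$(x,t)\mapsto(f(x),g(x,t))$, where $f$ is a global map of $G'$, $g$ is
Lipschitz, and the $g(x,\cdot)$ are uniformly bi-Lipschitz. So we may assume
that $\m$ is \emph{non-degenerate}, that is, $E=0$.

We define three graded ideals.
\begin{itemize}
\item $\fb$ is generated by all commutative $H$-invariant subspaces of $V_1$.
\item $\fa$ is the center of $\fb$.
\item $\fc$ is spanned by all triples $y,y',[y,y']$, where $y,y'\in V_1$ have
rank one and $[y,y']\ne0$.
\end{itemize}
For such a triple, $\ad y$ and $\ad y'$ have image $\R[y,y']$ and kill
$[\m,\m]$. By the Jacobi identity $[y,y']$ is central. Thus $\fc$ is an ideal,
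and $[\m,\fc]$ is central and lies in $V_2$. We have $\fc=0$ exactly when $\m$
has no Heisenberg factor in a graded central product decomposition.

An element $y$ of rank one commutes with each commutative $H$-invariant subspace
$U$. Otherwise the derivation in the rank one criterion would give $y\in U$, and
$U$ would not be commutative. Hence $[\fb,\fc]=0$.

\begin{thm}\label{thm:1}
Let $\m$ be non-degenerate, of infinite type, and not a real Heisenberg algebra.
Every quasiconformal homeomorphism of $G$ has the form $a\circ f_w$, where $a$
is affine, $f_w(x)=x\exp w(x)$, and
\[
w\colon G/\exp\fb\to\fa+\fc
\]
is a continuous function such that $w_1$ is Lipschitz and, for all $X\in V_1$,
\begin{equation}\label{eq:main}
Xw_2=[w_1,X]+\tfrac12[w_1,Xw_1],\qquad Xw_{j+1}=[w_j,X]\quad(j\ge2).
\end{equation}
Conversely, let $w$ be such a function.
\begin{enumerate}
\item If $\fc=0$, then $f_w$ is a bi-Lipschitz homeomorphism. In this case
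\eqref{eq:main} is linear and $f_w\circ f_{w'}=f_{w+w'}$.
\item In general $f_w$ is Lipschitz. It is bi-Lipschitz if and only if it is a
homeomorphism and $|\det Df_w|$ is bounded away from zero.
\end{enumerate}
\end{thm}

The proof uses the following statement about finite type.

\begin{thm}\label{thm:2}
Every global bi-Lipschitz map of a Carnot group of finite type is affine.
\end{thm}

Call a global map $f$ \emph{normalized} if $f(e)=e$ and $1$ belongs to the
essential range of $Df$. This can be achieved by composing with an affine map.

A distribution is \emph{polynomial along} a connected subgroup $L$ if it is
killed by all sufficiently long products of fields from the Lie algebra of $L$.
As $\m$ is nilpotent, its derivatives along $\m$ have the same property. A
bounded function that is polynomial along $L$ is constant on the cosets $xL$.

\begin{lem}\label{lem:ideal}
If $F$ is a Lipschitz function on $G$, then $\{Y\in\m\mid YF=0\}$ is an ideal.
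\end{lem}
\begin{proof}
Let $YF=0$ and $X\in V_1$. Then $XF$ is bounded and polynomial along
$\exp\R Y$. So $YXF=0$, and $[Y,X]F=0$.
\end{proof}

\begin{lem}\label{lem:cent}
Let $f$ be normalized, let $Df=1$ on $U\subset V_1$, and let $\ii$ be the ideal
generated by $U$. Then $w$ is invariant under $\exp\ii$, and $[w,\ii]=0$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:ideal}, $w_1$ is invariant under $\exp\ii$. So for
$n\in\exp\ii$ the maps $f\circ L_n$ and $f$ have the same differential, and
$f(nx)=f(n)f(x)$. Thus $f$ restricts to a homomorphism $\Phi$ on $\exp\ii$, and
\[
f(xn)=f(x)\Phi_x(n),\qquad\Phi_x=\Ad_{f(x)}^{-1}\Phi\Ad_x.
\]
The homomorphism $\Phi_x$ is Lipschitz, hence graded, so it equals
$Df(x)|_\ii$. Inner automorphisms do not change the graded part, so
$\Phi_x=\Phi$ for all $x$. By normalization $\Phi=1$, and both claims follow.
\end{proof}

\begin{lem}\label{lem:leaf}
Let $f$ be normalized, and let $Df$ preserve subspaces $U_0\subset U\subset V_1$,
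which generate subgroups $L_0\subset L$. Suppose that
$f\bmod L_0\colon G\to G/L_0$ is polynomial along $L$. Then
\[
(Df-1)U\subset U_0^*:=\{y\in U_0\mid[y,V_1]\subset[U_0,U_0]\}.
\]
The assumption always holds when $U_0=U$.
\end{lem}
\begin{proof}
Write $V_1=U_0\oplus C$ and $x_1=y(x)+c(x)$. The functions $c$ and
$\phi=x_2-\frac12[c,y]\bmod[U_0,U_0]$ are polynomials on $G/L_0$. For $X\in V_1$
a direct computation gives
\[
X(\phi\circ f)=\bigl[\,y\circ f+\tfrac12c\circ f,\ X(c\circ f)\bigr]
\bmod[U_0,U_0].
\]
The left side and $c\circ f$ are polynomial along $L$. The vectors $X(c\circ f)$
are bounded, hence constant along $L$, and they span $C$. Therefore
$f_1\bmod U_0^*$ is polynomial along $L$.

Being Lipschitz, this function has constant slope on each line $x\exp tY$,
$Y\in U$. Since $d(x\exp tY,x'\exp tY)=o(t)$ as $t\to\infty$, the slope does not
depend on $x$. By normalization it equals $Y$.
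\end{proof}

In particular, if $\m$ is non-degenerate, then $Df=1$ on every commutative
subspace that $Df$ preserves.

\begin{lem}\label{lem:str}
Let $\m$ be non-degenerate. Take any family of normalized maps, and let
$S\subset H$ be generated by the essential ranges of their differentials. Let
$J$ be the span of $(S-1)V_1$, and $\fj$ the ideal generated by $J$. Assume
Theorem~\ref{thm:2} in dimensions at most $\dim G$; if $S$ is reducible on
$V_1$, assume it only in smaller dimensions. Then all displacements take values
in $\fj$, and
\[
J=U_0\oplus U_1\oplus\dots\oplus U_p,\qquad[U_0,\fj]=0,\qquad
U_1,\dots,U_p\subset\fc.
\]
\end{lem}
\begin{proof}
Modulo $\exp\fj$ each $f$ has the same differential as the projection, so
$w\in\fj$. Let $U_0$ consist of the elements of $J$ that commute with $\fj$.
Suppose $U_0\ne J$, and take a minimal $S$-invariant subspace $U$ with
$U_0\subsetneq U\subset J$. By Lemma~\ref{lem:cent}, $S$ acts non-trivially on
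$U$. By Lemma~\ref{lem:leaf}, $U$ is not commutative.

Let $U$ generate $L$, and put $L'=L/\exp U_0$. This is a non-commutative Carnot
group, and $S$ is irreducible on its first layer $U/U_0$. If $S$ is reducible on
$V_1$, then $\dim L'<\dim G$. The maps $l\mapsto f(x)^{-1}f(xl)$ induce global
maps $\chi_x$ of $L'$.

If all $\chi_x$ were affine, Lemma~\ref{lem:leaf} for $U_0\subset U$ would give
$Df=1$ on $U$. So $L'$ is of infinite type and is not a complex Heisenberg
group. Suppose it is not a real Heisenberg group either, and let
$W\subset U/U_0$ be given by the Kleiner--M\"uller--Xie theorem. Since
$d(xl,x'l)=o(d(e,l))$ at infinity, the maps $\chi_x$ and $\chi_{x'}$ have the
same blow-downs. So $D\chi_xW$ does not depend on $x$, and by normalization it
equals $W$. This contradicts irreducibility.

Hence $L'$ is a real Heisenberg group, $[U,U]=\R z$ and $[U,z]=0$. By
Lemma~\ref{lem:leaf}, $(S-1)U$ lies in the invariant subspace
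$U^*=\{y\in U\mid[y,V_1]\subset\R z\}$. Irreducibility gives $U=U_0\oplus U_1$
with $U_1\subset U^*$, and the bracket on $U_1$ is non-degenerate. By the Jacobi
identity $z$ is central and $U_1$ commutes with $[\m,\m]$. So the non-zero
elements of $U_1$ have rank one, and $U_1\subset\fc$.

Finally, $J=U_1\oplus J'$, where $J'\supset U_0$ is the centralizer of $U$ in
$J$. It is $S$-invariant, and we repeat the argument inside $J'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Quasiconformal homeomorphisms of $G$ are bi-Lipschitz by the
Kleiner--M\"uller--Xie theorem. Apply Lemma~\ref{lem:str} to the family of all
normalized maps. It is stable under conjugation by $H$. So the subspace $U_0$
from the proof is commutative and $H$-invariant, and $U_0\subset\fb$.

By Lemma~\ref{lem:leaf}, $Df=1$ on $\fb\cap V_1$. By Lemma~\ref{lem:cent}, $w$
is invariant under $\exp\fb$, and $[\fj,\fb]=0$. Hence $U_0\subset\fa$ and
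$\fj\subset\fa+\fc$. For $w\in\fa+\fc$ the right side of~\eqref{eq:mc} is
\[
X+[X,w]+Xw-\tfrac12[w_1,Xw_1].
\]
It lies in $V_1$ and is bounded exactly when \eqref{eq:main} holds and $w_1$ is
Lipschitz. This proves the first assertion, and shows that any such $f_w$ is
Lipschitz.

If $\fc=0$, then $w'(x\exp w(x))=w'(x)$, so $f_{w'}\circ f_w=f_{w+w'}$ and
$f_{-w}$ is the inverse of $f_w$. In general, a Lipschitz homeomorphism with
Jacobian bounded away from zero is quasiconformal~\cite{hkst}. Its inverse is
then quasiconformal with bounded differential, hence Lipschitz.
\end{proof}

\begin{cor}
Let $G$ be as in Theorem~\ref{thm:1}, with $\fc=0$, and let $\Gamma,\Gamma'$ be
lattices in $G$. Every quasiconformal homeomorphism
$\Gamma\backslash G\to\Gamma'\backslash G$ is homotopic to an affine one.
\end{cor}
\begin{proof}
We may assume that it lifts to $f_w$. Let $\theta$ be the Maurer--Cartan form.
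The form $dw+[\theta,w]=(\nabla w_1)\theta_1$ is $\Gamma$-invariant and closed
for $d+\ad\theta$. By Nomizu's theorem with coefficients in the unipotent module
$\fa$, it is cohomologous to the form with averaged coefficients. So $w=w'+p$,
where $p$ is $\Gamma$-invariant and $w'$ solves~\eqref{eq:main} with $\nabla w'_1$
constant and zero on $\fb\cap V_1$. The map $f_{w'}$ is affine, and $f_{w'+tp}$
is an equivariant homotopy.
\end{proof}

\section{Groups of finite type}\label{sec:fin}
We prove Theorem~\ref{thm:2} by induction on the dimension. In this section and
the next, $G$ is of finite type and the theorem holds in smaller dimensions.
Call a global map \emph{slow} if $|w_1(x)-w_1(y)|\le Cd(x,y)^{1/2}$ for all
$x,y$. A slow affine map is a left translation. For small $v\in\g$ we write
$\exp v$ for the time one flow.

\begin{lem}\label{lem:reg}
Let $\cK\subset\End V_1$ be closed and convex. Suppose that every slow map with
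differential in $\cK$ is a left translation. Let $f_n$ be uniformly bi-Lipschitz
maps on $B_1$ with $Df_n\in\cK$, converging uniformly to the identity. Then for
large $n$ we have $f_n=\exp v_n$ on $B_{1/2}$, where $v_n\in\g$ and $v_n\to0$.
\end{lem}
\begin{proof}
At first assume only that the distance from $Df_n$ to $\cK$ tends to $0$
uniformly. Let $w^n$ be the displacements, and $\eps_n=\sup|w^n|$. We claim that
a subsequence of $w^n/\eps_n$ converges locally uniformly to an element of $\g$.

By~\eqref{eq:lin} the components of degree at least $2$ are equicontinuous. If
the first one is too, the limit solves $\cL w=0$, because $P(w^n)/\eps_n$
converges uniformly and $\nabla w^n_1\to0$ weakly. So it suffices to show that
\[
m_n=\sup_{x,y}\ \rho(x,y)^{1/2}\,\frac{|w^n_1(x)-w^n_1(y)|}{d(x,y)^{1/2}}
=O(\eps_n),
\]
where $\rho(x,y)$ is the distance from $\{x,y\}$ to $\partial B_1$.

Suppose $m_n/\eps_n\to\infty$. Choose $x,y$ that realize half of the supremum,
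and put $r=d(x,y)$. Then $r/\rho(x,y)\to0$. Let $W^n$ be the displacement of
\[
F_n(z)=\delta_{1/r}\bigl(f_n(x)^{-1}f_n(x\delta_rz)\bigr).
\]
It vanishes at $e$. For a bounded sequence $b_n>0$, we have $|W^n_1|=b_n$ at a
point of the unit sphere, while $W^n_1$ has H\"older constant at most $4b_n$ on
balls exhausting $G$. If $b_n\not\to0$, a limit of $F_n$ is a slow map with
differential in $\cK$ that is not a translation. If $b_n\to0$, then $F_n$ tends
to the identity, and by~\eqref{eq:lin} a subsequence of $W^n/b_n$ converges to an
element of $\g$. Its first component is a non-constant polynomial of sublinear
growth. Both cases are impossible, and the claim follows.

The claim has the following consequence. Given $\eta>0$, let $f$ have
sufficiently small displacement $\eps$ on $B_1$, and let $Df$ be sufficiently
close to $\cK$. Then there is $v\in\g$ with $|v|\le C\eps$ such that
$\exp(-v)\circ f$ has displacement at most $\eta\eps$ on $B_{1/2}$.

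Conjugate by $\delta_2$ and repeat. For small $\eta$ the changes of the
differential are summable, and the product of the corrections converges in the
local group $\exp\g$. We do this at every point $x\in B_{1/2}$. We get
$v(x)=O(\eps)$ such that $f$ and $\exp v(x)$ differ at $y$ by $O(d(x,y)^q)$,
where $q\to\infty$ as $\eta\to0$. The fields in $\g$ are polynomials of bounded
degree, so $|v(x)-v(y)|=O(d(x,y)^2)$ for large $q$. Hence $v(x)$ is constant.
\end{proof}

\begin{lem}\label{lem:red}
Let $Df$ preserve a subspace $0\ne U\subsetneq V_1$. Then $f$ is analytic, and
it is affine if it is global.
\end{lem}
\begin{proof}
Let $f$ be global and normalized. Since $\fc=0$, Lemma~\ref{lem:str} shows that
$w$ takes values in a commutative ideal. By~\eqref{eq:mc}, $\cL w=0$. So
$\nabla w_1$ is a bounded polynomial, and $f$ is affine.

For a local map, apply Lemma~\ref{lem:reg} with $\cK=\{A\mid AU\subset U\}$ to
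the maps $f\circ L_g\circ f^{-1}$. Near a given point they equal $\exp v(g)$ for
small $g$. This is a continuous local homomorphism of Lie groups, hence
analytic. So $f(gx)=\exp v(g)\,f(x)$ is analytic in $g$.
\end{proof}

\begin{lem}\label{lem:ext}
Fix a Euclidean norm on $\End V_1$, an element $A\in H$ and a bi-Lipschitz
constant. A map on $B_1$ that satisfies $\|Df\|\le\|A\|$ and is uniformly close
enough to $A$ is analytic on $B_{1/2}$.
\end{lem}
\begin{proof}
We first show that if a test function $\psi$ annihilates $\g$, then
\begin{equation}\label{eq:dual}
\Bigl|\int\langle w,\psi\rangle\Bigr|\le C\|\cL w\|_{L^1(B_C)}
\qquad\text{for all }w.
\end{equation}
Consider scalar left-invariant differential operators acting on $w$, modulo
those that factor through $\cL$. By Taylor's formula the graded dual of this
space is $\g$. Hence every operator with smooth coefficients that kills $\g$
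factors through $\cL$. Also, for a basis $v^i$ of $\g$ there are operators $c_i$
with $c_i(v^j)=\delta_{ij}$. So $w-\sum c_i(w)v^i$ and $dc_i(w)$ factor through
$\cL$. Each $\langle v^i,\psi\rangle$ has zero integral, so it is the divergence
of a compactly supported field. Integration by parts gives~\eqref{eq:dual}.

By Lemma~\ref{lem:reg} it suffices to prove that a slow map $f$ with
$\|A\,Df\|\le\|A\|$ is a translation. Expanding $\|A(Df-1)\|^2$, we get
$|\nabla w_1|^2\le\ell(\nabla w_1)$ for a linear form $\ell$. Let $w^R$ be the
displacement of $L_c\delta_{1/R}f\delta_R$, where $c$ is chosen layer by layer
so that $\int_{B_1}w^R=0$. Then $w^R\to0$ locally uniformly as $R\to\infty$.
Take a test function $\varphi\ge0$ equal to $1$ on $B_1$, and put
\[
m(R)=\int\varphi\,\ell(\nabla w^R_1),\qquad
\bar m(R)=\sup_{t\ge1}t^{1/4}m(tR).
\]
Integration by parts gives $m(R)=O(R^{-1/2})$. Suppose $f$ is not a translation.
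Then $0<\bar m<\infty$.

For $t\ge1$ the mean of $|\nabla w^R_1|^2$ over $B_t$ is at most
$Ct^{-1/4}\bar m(R)$. By~\eqref{eq:lin} and the Poincar\'e and Rellich theorems,
the family $w^R/\bar m(R)^{1/2}$ is precompact in $L^2_{\mathrm{loc}}$, and each
limit $v$ lies in $\g$. The polynomial $\nabla v_1$ decays in the mean, so it
vanishes. The condition $\int_{B_1}v=0$ then gives $v=0$, layer by layer.
By~\eqref{eq:lin} it follows that $\|\cL w^R\|_{L^1(B_C)}=o(\bar m(R))$.

Let $Tm(R)=m(2R)$, let $h$ be the top degree of $\g$, and put
$\Pi=\prod_{j=0}^h(T-2^j)$. For $v\in\g_j$, $j\ge0$, the function $\nabla v_1$ is
homogeneous of degree $j$, and for $v\in\m$ it is zero. So $\Pi m(R)$ is the
pairing of $w^R$ with a fixed test function that annihilates $\g$.
By~\eqref{eq:dual}, $\Pi m(R)=o(\bar m(R))$. Inverting each factor by a geometric
series, we get
\[
m(R)\le C\sup_{k\ge0}2^{k/4}|\Pi m(2^kR)|=o(\bar m(R)).
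\]
Hence $\bar m(R)=o(\bar m(R))$, a contradiction.
\end{proof}

\section{The irreducible case}\label{sec:irr}
Suppose that $G$ has a global map that is not affine. By Lemma~\ref{lem:red},
$H$ is irreducible on $V=V_1$, hence reductive. We derive a contradiction.

Choose a scalar product on $V$ such that $H$ is stable under transposition. Let
$K=H\cap O(V)$, let $\h$ be the Lie algebra of $H$, and let $\ft\subset\h$ be a
maximal commutative space of traceless symmetric elements. Let $\Delta$ be the
convex hull of the weights of $\ft$ on $V$. It contains $0$ in its interior.

The space $V$ is a direct sum of irreducible $\h$-modules, the \emph{blocks},
which are $H$-translates of one another. Their extreme weights have equal
length, so these are exactly the vertices of $\Delta$.

\subsection{A map that is affine on a half-space}
Let $E$ be the weight space of a vertex. By the Iwasawa decomposition, each
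$A\in H$ is conformal on each subspace $kE$, $k\in K$. These subspaces span $V$.
So we get a Euclidean norm on $\End V$ by letting $\|A\|^2$ be the mean of
$|AkX|^2$ over $k\in K$ and unit vectors $X\in E$. For $\xi\in V^*$ we write
$\xi(x)=\xi(x_1)$.

\begin{lem}\label{lem:half}
There are $A\in H$, $\xi\ne0$ and a global map $F\ne A$ such that $F=A$ on
$\{\xi\le0\}$ and $\|DF\|\le\|A\|$.
\end{lem}
\begin{proof}
Let $f$ be global and not affine, and let $\kappa$ be the essential supremum of
$\|Df\|$. By Lemma~\ref{lem:ext} and compactness, $f$ is analytic near each point
$x$ of differentiability where $\|Df(x)\|$ is close enough to $\kappa$. Let
$\Omega$ be the component of the set of analyticity that contains $x$.
By~\cite{co}, $\Omega\ne G$.

We find $q\in\partial\Omega$ and an analytic map $g$ near $q$ such that
$\|Dg(q)\|$ is again close to $\kappa$, and $f=g$ on an open set that
accumulates at $q$. If $f$ is affine on $\Omega$, any boundary point will do.

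Otherwise the automorphism $f_*$ of $\g$ induced on $\Omega$ does not preserve
$\m$. Then $\g_1\ne0$, since for $\g_1=0$ the nilradical of $\g$ is $\m$. It is
classical that $\g$ is now semisimple. Indeed, its radical is graded and
$H$-invariant. If it contained $V$, it would contain $\g_1$. Then $[\g_1,V]$
would act nilpotently on $V$, and would vanish by irreducibility. So a graded
Levi subalgebra contains $V$, and the radical has no negative part and is zero.

Thus $\fp=\m\oplus\g_0$ and $f_*\fp$ are parabolic, and the image of
$\fp\cap f_*\fp$ in $\g_0$ is parabolic. This image contains a maximal split
torus of symmetric elements. Lift it to a split torus of $\fp\cap f_*\fp$. The
lift is maximal in $f_*\fp$, so it contains the image under $f_*$ of the field of
dilations $\phi_t$ about some point. Moving $x$ slightly, we may assume that this
point is not $x$.

As long as the orbit of $x$ stays in $\Omega$, we have $f\phi_t=\phi'_tf$ near
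$x$ with $\phi'_t$ affine, and $Df(\phi_tx)=e^{tT}Df(x)$ with $T$ symmetric. Here
$T\ne0$, since otherwise $f_*$ would send a field of dilations to another one and
would preserve $\m$. So $\|Df(\phi_tx)\|^2$ is a non-constant sum of exponentials
with positive coefficients. In one direction it increases to infinity. Hence the
orbit leaves $\Omega$ in that direction at some point $q$, and
$g=\phi'_tf\phi_{-t}$ has the required properties.

Consider, near $q$, the open set where $f=g$ locally. By Bony's
theorem~\cite{bony}, it contains Euclidean balls that touch its boundary at
non-characteristic points $p$ arbitrarily close to $q$. (Otherwise it would be
invariant under horizontal flows.) Any blow-up of $f$ at $p$ equals $Dg(p)$ on a
half-space. As $f$ is not analytic near $p$, Lemma~\ref{lem:ext} keeps this
blow-up at a definite distance on $B_1$ from all elements of $H$ of norm
$\kappa$. Let $\|Dg(p)\|\to\kappa$ and pass to a limit.
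\end{proof}

\begin{lem}\label{lem:one}
The weight space of each vertex is one-dimensional.
\end{lem}
\begin{proof}
Suppose $\dim E\ge2$. Take $F$, $A$ and a unit $\xi$ from Lemma~\ref{lem:half}.
Choose unit vectors $X_k\in kE\cap\ker\xi$ measurably, and put
\[
p=\int_K\langle AX_k,(A-DF)X_k\rangle\,dk.
\]
On $H$ we have $\|A'\|^2=\int_K|A'X_k|^2dk$. Therefore
$2p\ge\int_K|(A-DF)X_k|^2dk$.

There is $c>0$ such that, whenever $\xi(y)=0$ and $r>0$, either $F=A$ on
$yB_{r/2}$ or $\int_{yB_r}p\ge cr^\nu$. Otherwise we rescale a sequence of
counterexamples to $B_1$. Since $p$ is affine in $DF$, the limit has $p=0$, so
$A^{-1}DF$ fixes a non-zero vector. By Lemma~\ref{lem:red} the limit is analytic,
hence equal to $A$. By Lemma~\ref{lem:ext} the maps of the sequence are
eventually analytic on $B_{1/2}$, and so equal to $A$ there.

Let $I(T)$ be the integral of $p\,e^{-\eps d(e,x)}$ over the slab
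$\{0<\xi<T\}$. The fields $X_k$ are tangent to the faces of the slab, and
$|F_1-Ax_1|\le CT$ inside it. If $F(x)\ne Ax$ at a point of the slab, the
integral of $p$ over $xB_{3T}\cap\{\xi<2T\}$ is at least $cT^\nu$. Integration by
parts and Fubini's theorem give
\[
I(T)\le C\eps T\,I(2T)\qquad\text{for }\eps T\le1.
\]
Iterate $\nu+1$ times, use $I\le C\eps^{-\nu}$, and let $\eps\to0$. We get $p=0$.
So $F=A$, a contradiction.
\end{proof}

In particular, the blocks are absolutely irreducible, and each vertex belongs to
only one of them.

\subsection{A map with small support}
By Lemma~\ref{lem:red}, a global map that is the identity on an open set, but not
everywhere, has an irreducible set of differentials.

\begin{lem}\label{lem:mean}
There is a global map $\chi\ne\mathrm{id}$ that is the identity for large
$|x_1|$, and a probability measure $\mu$ whose support is the essential range of
$D\chi$, such that $\det>0$ on this support and
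\begin{equation}\label{eq:mean}
\int A\,d\mu(A)=1\quad\text{on the homology }H_*(\m).
\end{equation}
\end{lem}
\begin{proof}
If $C$ is the set of points moved by both $a$ and $b$, then $aba^{-1}b^{-1}$
moves only points of $C\cup aC\cup bC$. Let $b\ne\mathrm{id}$ be supported in a
half-space $\{\eta\ge c\}$. If $a$ commutes with all $L_gbL_g^{-1}$, then it
preserves their supports, and hence all half-spaces $\{\eta\ge c'\}$. So
$\eta\circ a=\eta$, and the differentials of $a$ are reducible.

Apply this to $a=A^{-1}F$ and $b=\delta_{-1}a\delta_{-1}$. We get a non-trivial
commutator supported in a slab. It moves points by a bounded distance. Further
commutators with its affine conjugates give a map $\rho\ne\mathrm{id}$ that is
supported in $\{|x_1|\le C\}$ and moves points by a bounded distance. After
conjugation by a translation, $\rho(e)_1\ne0$.

Call $x$ and $y$ equivalent if $\phi(x)_1=\phi(y)_1$ for all global maps $\phi$.
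This relation is invariant under global maps. So its classes are the cosets of a
closed dilation-invariant subgroup $N\subset[G,G]$. By Lemma~\ref{lem:ideal}, $N$
is normal. Hence the differential of every global map is $N$-invariant.

Choose global maps $\phi^1,\dots,\phi^n$ whose first components separate $e$ from
each point of the unit sphere of $G/N$. Take $x$ near $e$ where they are all
differentiable, and arrange that $\phi^i(x)=e$. Put
$\rho_i=(\phi^i)^{-1}\delta_{t_i}\rho\,\delta_{t_i}^{-1}\phi^i$, where
$1\gg t_1\gg\dots\gg t_n>0$. By differentiability
$\phi^{i+1}(\rho_ix)_1\ne0$, so $\rho_{i+1}$ fixes $\rho_ix$. Define
\[
\chi_1=\rho_1,\qquad\chi_{i+1}=\rho_{i+1}\chi_i^{-1}\rho_{i+1}^{-1}\chi_i.
\]
By induction $\chi_ix=\rho_ix\ne x$. The map $\chi_n$ moves points by $O(t_1)$,
and all $|\phi^i_1|$ are $O(t_1)$ on its support. So it is the identity over a
neighborhood of the unit sphere of $G/N$. Let $\chi$ equal $\chi_n$ over the unit
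ball and the identity elsewhere. Let $\mu$ be the distribution of $D\chi$ on this
ball.

Next, the matrix coefficients of $Df$ on $H^*(\m)$ are weakly continuous under
locally uniform convergence of uniformly Lipschitz maps. By Poincar\'e duality
they have the form $(Df)^*\alpha\wedge\beta$, with $\alpha,\beta$ closed and as
in the approximation theorem. Let $\tilde f(x,r)=f_r(x)$. For a test function
$\varphi$,
\[
\frac{d}{dr}\int\varphi\,f_r^*\alpha\wedge\beta
=\pm\int d\varphi\wedge i_{\partial_r}\tilde f^*\alpha\wedge\beta.
\]
By scaling, the component $V_j\to V_i$ of $d\tilde f$ is $O(r^{i-j})$, where
$\partial_r$ counts as a vector of degree $1$. Since $d\varphi$ has weight at
least $1$, the right side is bounded for $r\le1$. So these integrals converge as
$r\to0$ uniformly in $f$, which proves weak continuity. By change of variables
$|\det Df|$ is weakly continuous as well.

Compose the conjugates of $\chi$ by left translations that run over a maximal
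$3$-separated subset of $G/N$. Their supports are disjoint, so the result is a
global map. Its blow-downs converge to the identity, and the translated balls
have positive lower density. Weak continuity gives~\eqref{eq:mean} and
$\int|\det A|\,d\mu=1=\int\det A\,d\mu$.
\end{proof}

Let $S$ be the group generated by the support of $\mu$. It is irreducible on $V$.

\subsection{Two obstructions}
Fix a Weyl chamber in $\ft$, and let $M$ be its stabilizer in $K$.

\begin{lem}\label{lem:cone}
Let $v\in H_*(\m)$ be a homogeneous class of $\ft$-weight $\lambda\ne0$, killed by
the positive root spaces. If $v$ is fixed by all elements of $M$ that fix
$\lambda$, then $v=0$.
\end{lem}
\begin{proof}
Take a scalar product on $H_*(\m)$ compatible with transposition. For $m\in M$,
either $mv=v$ or $mv\perp v$. So $\langle hv,v\rangle\ge0$ on the open Bruhat
cells, and hence for all $h\in H$. Therefore the closed convex cone generated by
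$Hv$ contains no line.

By~\eqref{eq:mean}, each $A\in S$ preserves each extreme ray of this cone. So $A$
is diagonalizable on the span $R$ of the cone. The identity component of $H$
moves the extreme rays continuously, so it preserves the eigenspaces of $A$. Thus
$S$ commutes with $\h$ on $R$.

Let $\h'$ be the kernel of the action of $\h$ on $R$, and $\h''$ its orthogonal
complement for the trace form. Then $S$ centralizes $\h''$. By Schur's lemma the
symmetric elements of $\h''$ are scalars. Hence $\ft\subset\h'$, and $v=0$.
\end{proof}

Let $m+1$ be the least degree in which $\m$ has relations. We regard the
relations of this degree as elements of $V^{\otimes(m+1)}$.

\begin{lem}\label{lem:lift}
Let $R$ be an $H$-invariant space of relations of degree $m+1$. Suppose that for
some $\xi\in V^*$ the tensor $\xi^{\otimes m}\otimes\eta$ annihilates $R$ only
when $\eta\in\R\xi$. Let $\fk$ be the Lie algebra with generators $V$ and
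relations $R$. Then the kernel $\ii$ of $\fk\to\m$ is central, $S$ acts trivially
on it, and $\dim\fk<\infty$.
\end{lem}
\begin{proof}
The space $Z=\ii/[\fk,\ii]$ is finite-dimensional. Write the Carnot group of
$\fk/[\fk,\ii]$ as $G\times Z$, with horizontal lifts given by $dz=\beta$. For a
basis $X_j$ of $V$ put $\sigma_j=(\chi^*\beta-\beta)(X_j)$. We claim that
\begin{equation}\label{eq:sigma}
\sum r_j\sigma_j=0\qquad\text{for }r=\sum r_j\otimes X_j\in R,
\end{equation}
where $r_j\in V^{\otimes m}$ acts as a differential operator.

Take a horizontal broken line $\Gamma$ whose lift to a free nilpotent group of
large step ends at $\exp r$. It is closed in $G$ and in $G\times Z$. By Taylor's
formula, $t^{-m-1}\int_{x\delta_t\Gamma}\sigma$ tends to $\sum r_j\sigma_j$ in the
sense of distributions as $t\to0$. On the other hand, this integral is the
holonomy of the loop $\chi(x\delta_t\Gamma)$. It is $O(t^{m+1})$, since $Z$ has
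degrees at least $m+1$. At points of differentiability it is $o(t^{m+1})$, since
$D\chi(x)r\in R$. This proves~\eqref{eq:sigma}.

Choose the basis so that $\xi(X_1)=1$, and put
$h(x)=\int_{-\infty}^0\sigma_1(x\exp tX_1)\,dt$. The distributions
$\sigma'_j=\sigma_j-X_jh$ satisfy~\eqref{eq:sigma}, vanish for $\xi\ll0$, and have
$\sigma'_1=0$. By assumption, \eqref{eq:sigma} contains a square system for the
remaining $\sigma'_j$ for which the hyperplanes $\{\xi=c\}$ are
non-characteristic. Holmgren's theorem applies at all their points, uniformly by
left invariance. Hence $\sigma'=0$.

So $(x,z)\mapsto(\chi(x),z+h(x))$ preserves horizontal curves and is a
bi-Lipschitz lift of $\chi$. It commutes with $Z$, so $S$ acts trivially on $Z$.
The lift is the identity for $\xi\ll0$, and we can repeat the argument for it.
Thus $S$ acts trivially on $[\fk,\ii]/[\fk,[\fk,\ii]]$. This space is a quotient
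of $V\otimes Z$, so it is zero. By the grading, $[\fk,\ii]=0$.
\end{proof}

\subsection{Edges}
For an edge $F$ of $\Delta$, let $V_F$ be the sum of the weight spaces in $F$, and
$\m_F$ the subalgebra it generates. If no root is parallel to $F$, then
$\dim V_F=2$. Otherwise $V_F$ is an absolutely irreducible module over a simple
algebra $\fs_F$ of real rank one, with one-dimensional highest weight space.

Such a module is self-dual. Unless it is an even-dimensional module of
$\mathfrak{sl}(2,\R)$, it is spherical by the Cartan--Helgason
theorem~\cite{helgason}. For $\mathfrak{so}(n,1)$ and $\mathfrak{su}(n,1)$, the
spherical modules are the polynomials of degree at most $d$, respectively of
bidegree at most $(d,d)$, on the unit sphere of $\R^n$ or $\C^n$.

\begin{lem}\label{lem:edge}
If $\dim\ft\ge2$, then $\m_F$ is commutative for each edge $F$.
\end{lem}
\begin{proof}
Suppose not, and let $K_F\subset K$ be the stabilizer of $V_F$. We claim that each
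$k\in K_F$ fixes a non-zero vector of $\m_F$.

If $\dim V_F=2$, a reflection fixes a vector of $V_F$, and a rotation fixes
$[V_F,V_F]$. If $k$ induces an inner automorphism of $\fs_F$, then $\pm k$ lies in
a maximal torus of the complexified group. It fixes the zero weight space of
$[V_F,V_F]$, which is non-zero because $V_F$ is self-dual.

Outer automorphisms occur only for $\mathfrak{so}(n,1)$ and $\mathfrak{su}(n,1)$,
and then $k$ has both eigenvalues $\pm1$ on $V_F$. This is clear for
$\mathfrak{sl}(2,\R)$. In the other cases $\pm k$ comes from an orientation
reversing isometry of $\R^n$ or an antiunitary map of $\C^n$. It fixes the
constants. It either negates a real linear function, or swaps two orthogonal
complex lines and negates $|z_1|^2-|z_2|^2$. The claim follows.

So the Euler characteristic of $H_*(\m_F)^{K_F}$ is $\int_{K_F}\det(1-k)\,dk=0$.
Hence there is an invariant class of some homogeneity $a>0$. As
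$\delta_{-1}\in K_F$, the number $a$ is even. The chains of $\m$ of homogeneity
$a$ with weights in $aF$ are exactly those of $\m_F$, so this class is non-zero in
$H_*(\m)$.

Choose the chamber so that $F$ is defined by a dominant functional, and let $v$ be
the component of highest weight of the class. By the Iwasawa decomposition of
$\fs_F$ it is killed by the positive root spaces. Its weight is not a vertex of
$aF$, by Lemma~\ref{lem:one} and since $a\ge2$. So an element of $M$ that fixes
this weight lies in $K_F$ and fixes $v$. Since $0\notin F$, this contradicts
Lemma~\ref{lem:cone}.
\end{proof}

\subsection{The case $\dim\ft=1$}
Lemma~\ref{lem:one} excludes $\ft=0$. Let $\dim\ft=1$, so that $\Delta$ is an edge.

\emph{(a) $V$ is a spherical module of $\fs=\fs_\Delta$.} Then $V$ has a
non-degenerate quadratic form $q$, invariant under $\fs$ and $K$.

The zero weight space of a Cartan subalgebra of $\fs^\C$ in $\m^\C$ has dimension
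at least $2$. Indeed, $V_2$ has a zero weight, and so does $V_1$ unless
$\fs=\mathfrak{so}(2k-1,1)$. In that case the components of $V_2$ have highest
weights $(a,b,0,\dots,0)$ with $a,b$ odd. For $k\ge3$ each is a Cartan product of
the adjoint module and a module with a zero weight. For $k=2$ they occur in
conjugate pairs.

Hence the integral of $\det(1-\delta_tu)$ over the compact form of $\fs$ is
divisible by $(1-t)^2$, and is not $1\pm t^\nu$. So $H_*(\m)$ has an
$\fs$-invariant class $v$ of homogeneity $a$, with $0<a<\nu$. We have
$|Av|=(\det A)^{a/\nu}|v|$ on the support of $\mu$. By~\eqref{eq:mean} and
Jensen's inequality, $\det D\chi=1$. So $D\chi$ preserves $q$, and the Piola
identity becomes $\sum q^{ij}X_iX_jw_1=0$. Holmgren's theorem, with a
non-isotropic $\xi$, gives $w_1=0$. This is a contradiction.

\emph{(b) $V=S^d\R^2$ over $\mathfrak{sl}(2,\R)$ with $d$ odd; or $\h$ is
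commutative and $V=\R^2$, in which case we put $d=1$.} Let $X,Y$ be the two highest
weight vectors. Give a vector of homogeneity $a$ and weight $ad-2k$ the bidegree
$(a,k)$. Call a bidegree \emph{forbidden} if $a,k$ are even and $ad>2k$. By
Lemma~\ref{lem:cone}, no highest weight class has forbidden bidegree.

No vector of $\m$ has forbidden bidegree either. Let $P=\prod(1-x^ay^k)$ over a
basis of $\m$, with an extra factor $1-y$ in the case of $\mathfrak{sl}(2,\R)$. For
$ad>2k$ its coefficients count highest weight classes with signs. So the part of
$P$ that is even in both variables has no monomial of positive weight. But this
part has constant term $1$, and is divisible by each factor of even bidegree. A
forbidden factor would produce such a monomial.

If $d\ge3$, the bidegree $(2,2)$ is forbidden, so $[X,Y]=0$. This case is treated
in the next subsection.

Let $d=1$. Put $Y_j=(\ad X)^jY$, and let $Y_r$ be the last non-zero term. Finite
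type and the symmetry between $X$ and $Y$ give $r\ge2$. Suppose the bracket has a
kernel on $\bigwedge^2\langle Y_0,\dots,Y_r\rangle$. The kernel contains a
homogeneous vector $z$ killed by $\ad X$. By the Clebsch--Gordan formula, $z$ has
odd homogeneity, at least $r+2$. So $X\wedge z$ is a cycle of forbidden bidegree
$(a,2)$. A chain of bidegree $(a,k)$ has at most $k+1$ factors. Hence this cycle
is of highest weight and is not a boundary, a contradiction.

So the bracket is injective. If $r\ge3$, then $[Y_1,Y_3]$ has the forbidden
bidegree $(6,2)$. If $r=2$, the relations of least degree are $(\ad X)^3Y$ and
$(\ad Y)^3X$. They satisfy the assumption of Lemma~\ref{lem:lift} when
$\xi(X)\ne0$. But they hold in the positive part of the affine algebra
$A_1^{(1)}$, which is infinite-dimensional. This is again a contradiction.

\subsection{End of the proof of Theorem~\ref{thm:2}}
The assumption of Lemma~\ref{lem:lift} is Zariski open in $\xi$, so we may check it
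over $\C$.

Suppose first that there are several blocks. Then $\dim\ft\ge2$. Let $R$ be the
$H$-span of the bivectors $X\wedge X'$, where $X,X'$ are weight vectors of adjacent
vertices in different blocks. These are relations by Lemma~\ref{lem:edge}. If
$\xi\wedge\eta$ annihilates $R$, then
\[
\eta(hX)/\xi(hX)=\eta(hX')/\xi(hX')
\]
on the connected complex group of $\h$. For generic $\xi$ the denominators have no
common component. So each side is a regular function on a projective orbit, and is
constant. The graph of $\Delta$ is connected, hence $\eta\in\C\xi$, and
$\dim\fk<\infty$.

But $\fk$ maps onto the free Lie algebra on any block, so the blocks are lines. It
then maps onto the free Lie algebra on any two non-adjacent vertices. So all
vertices are adjacent, and $\fk$ is commutative. This contradicts finite type.

Now let $V$ be a single block. Let $X$ be a highest vector for
$\fs=[\h,\h]^\C$, of weight $\lambda$. Choose a simple root $\alpha_i$ for which
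the lowering operator gives $Y=f_iX\ne0$. By Lemma~\ref{lem:one} the weights of $X$
and $Y$ are distinct points of an edge. So $[X,Y]=0$, by Lemma~\ref{lem:edge} or by
case (b).

Let $R$ be the least real $H$-invariant space whose complexification contains
$X\wedge Y$. Its components have highest weights $2\lambda-\alpha_j$, $j\in I$,
where $I$ is an orbit of a group of diagram automorphisms that fix $\lambda$.

Regard $\xi,\eta$ as sections of a line bundle on the flag variety. If
$\xi\wedge\eta$ annihilates $R$, then $\eta/\xi$ is constant on the fibers of the
$\mathbb P^1$-fibration given by $\alpha_i$. So its polar divisor is a union of
fibers on which $\xi$ vanishes. For generic $\xi$ such fibers fill a set of
codimension at least $2$. Hence $\eta\in\C\xi$, and $\dim\fk<\infty$.

If $f_jX\ne0$ for some $j\notin I$, the vectors $f_j^kX$ generate a free subalgebra
of $\fk$. So $I$ is the support of $\lambda$. Add a node $0$ to the diagram of
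$\fs$, with $a_{j0}=-\lambda(\alpha_j^\vee)$ and $a_{0j}=-1$ for $j\in I$. Grade the
resulting Kac--Moody algebra by this node. Its negative part is a quotient of
$\fk^\C$. So the new diagram is of finite type~\cite{kac}, and by Kostant's
description of $H_2$ in~\cite{kostant}, $\fk^\C$ is the nilradical of a maximal
parabolic subalgebra.

The node $0$ is not shorter than its neighbors, and these are permuted transitively
by automorphisms. So it is an end node, the middle node of $A_{2k-1}$, or the
central node of $D_4$. In Bourbaki's numbering, the nilradical is commutative or
Heisenberg except for
\[
(E_7,\alpha_2),\qquad(E_8,\alpha_2),\qquad(E_8,\alpha_1),\qquad(F_4,\alpha_4).
\]
Quotients of commutative and Heisenberg algebras have infinite type, so only these
four cases remain.

Here $V^\C$ is $\bigwedge^3\C^7$, $\bigwedge^3\C^8$, a half-spin module of $D_7$, or
the spin module of $B_3$. The center of $\fk$ is a non-trivial irreducible
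$\fs$-module, so $S$ does not act trivially on it. Thus $\m=\fk$. By
Lemma~\ref{lem:one} and the Satake diagrams, $\h$ is split. No diagram automorphism
of $\fs$ other than the identity fixes $\lambda$. So $M$ acts on root vectors by
characters of $Q/2Q$, where $Q$ is the root lattice of the large diagram.

Let $\Phi$ be the set of roots of $\m$ on which a given regular linear form is
negative. The exterior product of the corresponding root vectors is the only chain
of its weight. So it is a non-zero class, and it is of highest weight for a suitable
chamber. We choose $\Phi$ as follows, in standard coordinates.
\begin{itemize}
\item For $(E_7,\alpha_2)$ and $(E_8,\alpha_2)$, take the roots of $\m$ in the
subsystem $D_5$ spanned by $\alpha_2,\dots,\alpha_6$. Their sum is $(4,4,4,4,4)$.
\item For $(E_8,\alpha_1)$, take those in the subsystem $D_5$ spanned by
$\alpha_1,\dots,\alpha_5$. Their sum is $(8,0,0,0,0)$.
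\item For $(F_4,\alpha_4)$, the roots of $\m$ are those with positive first
coordinate. Take the form $(1,11,5,3)$. The sum is $(5,-3,-1,-1)$.
\end{itemize}
Each sum lies in $2Q$ and is non-zero on $\ft$. This contradicts
Lemma~\ref{lem:cone} and completes the proofs of Theorems~\ref{thm:2}
and~\ref{thm:1}.\qed

\section{Examples}
Suppose that $\m$ is non-degenerate and that its elements of rank one span a
maximal commutative subspace $U$ of $V_1$. Then $\fc=0$. Every commutative
$H$-invariant subspace commutes with $U$, so $\fb$ is generated by $U$. This covers
the first two examples.

\subsection{Jet spaces}
Let $G=J^k(\R^n,\R^m)$ with $k\ge1$ and $(k,m)\ne(1,1)$. The elements of rank one
span $S^k(\R^n)^*\otimes\R^m$. So $\fa=\fb$ is the vertical ideal, and
$G/\exp\fb=\R^n$. By Theorem~\ref{thm:1}, the quasiconformal homeomorphisms are, up
to affine maps, the additions of $k$-jets of functions $\R^n\to\R^m$ whose
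derivatives of order $k$ are Lipschitz. For $n=m=1$ this is the theorem
of~\cite{xie1}.

\subsection{Kronecker blocks}
Consider the metabelian algebra from~\cite{dr} with brackets $[x_i,y_{i-1}]=z_1$ and
$[x_i,y_i]=z_2$, $1\le i\le m$. Its elements of rank one span
$\langle y_0,\dots,y_m\rangle$. The maps $f_w$ correspond to pairs of functions
$h_1,h_2$ on $\R^m$ with Lipschitz gradients such that
$\partial_{i+1}h_1=\partial_ih_2$ for $1\le i<m$.

\subsection{Shears given by CR functions}
Let $V_1=\C^2$ and $V_2=\R\oplus\C$, with
\[
[(\zeta,p),(\zeta',p')]=(\operatorname{Im}\bar\zeta\zeta',\ \zeta p'-\zeta'p).
\]
Every non-zero real element of $V_1$ has rank at least $2$. The last components of
$V_1$ and $V_2$ form a commutative ideal. The quotient is the Heisenberg group,
with coordinates $(\zeta,t)$.

For $w_1=(0,p)$ and $w_2=(0,h)$, system~\eqref{eq:main} says that $Xh=-p\zeta'$ for
$X=(\zeta',0)$. Thus $h$ is a CR function. Let $\tau=|\zeta|^2+4it$, and let $g$ be
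holomorphic in the right half-plane with bounded derivative. Then $h=g(\tau)$ and
$p=-2\bar\zeta g'(\tau)$ solve the system, and $p$ is Lipschitz by the Cauchy
estimate. For suitable $g$ the bi-Lipschitz map $f_w$ is not smooth. So the absence
of real elements of rank at most one implies neither that global maps are affine
nor that they are smooth.

\subsection{Remarks}
1. Theorem~\ref{thm:1} is a global statement. Local maps need not preserve the
cosets of $\exp\fb$, as point transformations of jet spaces show. We do not address
the local form of the question of~\cite{kmx1,kmx2}.

2. Quasiconformal homeomorphisms of $G$ are the boundary maps of the
quasi-isometries of the Heintze group $G\rtimes\R$ that fix its distinguished
boundary point. So Theorem~\ref{thm:1} describes these quasi-isometries up to
bounded distance.

\begin{thebibliography}{99}
\bibitem{bony} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et
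unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).
\bibitem{co} M.~Cowling, A.~Ottazzi, \emph{Global contact and quasiconformal
mappings of Carnot groups}, Conform. Geom. Dyn. 19 (2015).
\bibitem{dr} B.~Doubrov, O.~Radko, \emph{Graded nilpotent Lie algebras of infinite
type}, J. Lie Theory 20 (2010).
\bibitem{epstein} D.~Epstein, \emph{The simplicity of certain groups of
homeomorphisms}, Compositio Math. 22 (1970).
\bibitem{hkst} J.~Heinonen, P.~Koskela, N.~Shanmugalingam, J.~Tyson, \emph{Sobolev
classes of Banach space-valued functions and quasiconformal mappings}, J. Anal.
Math. 85 (2001).
\bibitem{helgason} S.~Helgason, \emph{Groups and geometric analysis}, Academic
Press, 1984.
\bibitem{kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, Cambridge Univ.
Press, 1990.
\bibitem{kmx1} B.~Kleiner, S.~M\"uller, X.~Xie, \emph{Pansu pullback and rigidity of
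mappings between Carnot groups}, arXiv:2004.09271.
\bibitem{kmx2} B.~Kleiner, S.~M\"uller, X.~Xie, \emph{Sobolev mappings between
nonrigid Carnot groups}, arXiv:2112.01866.
\bibitem{kostant} B.~Kostant, \emph{Lie algebra cohomology and the generalized
Borel--Weil theorem}, Ann. of Math. 74 (1961).
\bibitem{lx} E.~Le~Donne, X.~Xie, \emph{Rigidity of fiber-preserving quasisymmetric
maps}, arXiv:1501.02391.
\bibitem{lelmi} J.~Lelmi, \emph{On the smoothness of $C^1$-contact maps in
$C^\infty$-rigid Carnot groups}, arXiv:2006.06772.
\bibitem{ow} A.~Ottazzi, B.~Warhurst, \emph{Contact and 1-quasiconformal maps on
Carnot groups}, arXiv:1001.3817.
\bibitem{pansu} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).
\bibitem{simon} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. 5 (1997).
\bibitem{tanaka} N.~Tanaka, \emph{On differential systems, graded Lie algebras and
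pseudo-groups}, J. Math. Kyoto Univ. 10 (1970).
\bibitem{tartar} L.~Tartar, \emph{Compensated compactness and applications to partial
differential equations}, Heriot-Watt Symposium IV, Pitman, 1979.
\bibitem{vinberg} E.~Vinberg, \emph{Invariant convex cones and orderings in Lie
groups}, Funct. Anal. Appl. 14 (1980).
\bibitem{xie1} X.~Xie, \emph{Quasiconformal maps on model filiform groups}, Michigan
Math. J. 64 (2015).
\bibitem{xie2} X.~Xie, \emph{Quasiconformal maps on non-rigid Carnot groups},
arXiv:1308.3031.
\end{thebibliography}

\end{document}
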